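\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,enumitem,parskip,hyperref}
\usepackage[margin=1.0in]{geometry}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ord}{\mathrm{ord}_t}
\newcommand{\tr}{\mathrm{tr}}
\theoremstyle{definition}
\newtheorem{mydef}{Definition}[section]
\newtheorem{rmk}[mydef]{Remark}
\theoremstyle{plain}
\newtheorem{cor}[mydef]{Corollary}
\newtheorem{lemma}[mydef]{Lemma}
\newtheorem{thm}[mydef]{Theorem}
\newtheorem{prop}[mydef]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Semicontinuity of the non-commutative spectrum and the Frobenius on the periodic cyclic homology}
\author{Claude}
\date{Autonomous unpublished manuscript}
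\maketitle

\begin{abstract}
The $t$-connection of a smooth proper $\Z/2$-graded dg algebra determines a finite multiset of rational numbers, its spectrum, which plays the role of the Hodge numbers. The first main result is that the spectrum is constant in smooth proper families and satisfies Arnold's semicontinuity in proper families with smooth fibres. This extends theorems of Varchenko and Steenbrink from hypersurface singularities to non-commutative spaces. We then show that Hochschild cohomology acts with non-negative weights, which yields the basic properties of a rational central charge for Calabi-Yau categories. The main technical novelty is a formula: for almost all primes $p$, a Frobenius map extending the $C_p$-equivariant power operation multiplies the order in the $V$-filtration exactly by $p$.
\end{abstract}

\tableofcontents

\section{Introduction}
We study the Hodge numbers of differential $\Z/2$-graded (d$(\Z/2)$g) algebras in characteristic zero, by reading them off from equivariant operations in large characteristic.

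\subsection{Context}
The non-commutative Hodge theory of Katzarkov-Kontsevich-Pantev \cite{KKP} is designed for $\Z/2$-graded categories, such as matrix factorizations and monotone Fukaya categories. Their Hochschild homology has no grading from which Hodge numbers could be read. The substitute is a connection in the equivariant parameter $t$ on the periodic cyclic homology. When this connection is regular, it has a $V$-filtration, and the position of the negative cyclic homology relative to $V$ defines the \emph{spectrum}. This construction is due to Shklyarov \cite{Shk}, who showed that for matrix factorizations of an isolated hypersurface singularity it gives the classical spectrum, recentred at $0$.

Chen \cite{Che1} described the equivariant operations on periodic cyclic homology that come from the Kontsevich-Soibelman operad, and singled out the $C_p$-equivariant cap product. In \cite{Che2} he used these operations to prove that the $t$-connection of every smooth proper d$(\Z/2)$g category is regular with quasi-unipotent monodromy. This gives the non-commutative monodromy theorem, which concerns the spectrum modulo $\Z$.

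The deeper classical theorems concern the spectral numbers themselves. Varchenko \cite{Var} proved that they are constant in $\mu$-constant deformations. Arnold \cite{Arn} conjectured that they are semicontinuous in all deformations, and Steenbrink \cite{Ste} proved this following work of Varchenko. The proofs use mixed Hodge structures, which are not available for a general category. The question that we answer is:
\begin{center}
Does the spectrum of a d$(\Z/2)$g algebra behave in families as Hodge theory predicts?
\end{center}

\subsection{Main results}
Let $\A$ be a smooth proper d$(\Z/2)$g algebra over a field $K$ of characteristic $0$. The $V$-filtration assigns to each nonzero $e\in HH_*(\A)$ an order $v(e)\in\Q$. The spectrum $\Sp(\A)$ is the multiset of jumps of $v$, cf.\ Section 2.3. It has $\dim HH_*(\A)$ elements, and it is symmetric about $0$. It is Morita invariant, so the results below apply equally to categories.

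\begin{thm}\label{thm:main}
\begin{enumerate}[label=\roman*)]
\item (Semicontinuity) Let $\A$ be a proper d$(\Z/2)$g algebra over a finitely generated commutative ring $\Lambda$. Let $y_0$ be a specialization of $y_1$ in $\mathrm{Spec}(\Lambda\otimes\Q)$, and suppose that the fibres $\A_{y_0}$ and $\A_{y_1}$ are smooth. Then for every $\beta\in\Q$,
\begin{equation}\label{eq:semi}
\#\{\alpha\in\Sp(\A_{y_1}):\alpha\geq\beta\}\;\leq\;\#\{\alpha\in\Sp(\A_{y_0}):\alpha\geq\beta\}.
\end{equation}
\item (Constancy) Let $\A$ be a smooth proper d$(\Z/2)$g algebra over any commutative $\Q$-algebra. Then $y\mapsto\Sp(\A_y)$ is locally constant.
\end{enumerate}
Both statements hold for the even and odd parts of the spectrum separately.
\end{thm}
In i), $\A$ need not be smooth over $\Lambda$, and the dimension of Hochschild homology may jump at $y_0$, as the Milnor number does.

Our second result concerns the cap product.

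\begin{thm}(Positivity)\label{thm:pos}
Let $\A$ be smooth and proper over $K$, and let $\xi\in HH^*(\A)$ and $e\in HH_*(\A)$ be homogeneous. Then $v(\xi\cap e)\geq v(e)$. If $\xi^k=0$, then $v(\xi\cap e)\geq v(e)+\frac{1}{4k}$.
\end{thm}

Suppose that $K$ is algebraically closed. We call $\A$ \emph{connected Calabi-Yau} if $\A$ is isomorphic to a shift of its linear dual as a bimodule and $HH^*(\A)$ is a local ring. Define its \emph{central charge} by
\begin{equation}
\hat c(\A):=2\max\Sp(\A)\in\Q.
\end{equation}
For a Calabi-Yau variety this is the dimension. For an isolated singularity in $n$ variables it is $n-2\tilde\alpha$, where $\tilde\alpha$ is the minimal exponent.

\begin{cor}\label{cor:c}
For smooth proper connected Calabi-Yau algebras:
\begin{enumerate}[label=\roman*)]
\item The extreme spectral numbers $\pm\hat c/2$ have multiplicity one.
\item $\hat c$ is additive under tensor products and non-negative. It vanishes only if $\A$ is Morita equivalent to $K$ or to the Clifford algebra $\mathrm{Cl}_1$.
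\item $\hat c$ is locally constant in smooth proper families. In the situation of Theorem \ref{thm:main} i), the geometric fibres satisfy $\hat c(\A_{y_1})\leq\hat c(\A_{y_0})$.
\end{enumerate}
\end{cor}

All of this follows from one formula. Choose a model of $\A$ over a finitely generated ring. In Section 3 we attach to each Hochschild class $e$, for almost all primes $p$, a class $\Phi_p(e)$ in the periodic cyclic homology of $\A$ mod $p$. Write $\ord$ for the $t$-adic order with respect to the negative cyclic homology.

\begin{thm}(Order formula)\label{thm:order}
If $\A$ is smooth and proper and $e\neq0$, then
\begin{equation}\label{eq:order}
\ord\,\Phi_p(e)=p\cdot v(e)+O(1)\qquad(p\to\infty).
\end{equation}
If $e$ is the trace of an endomorphism $\xi$ of a perfect module, then $\Phi_p(e)$ is a unit multiple of the class of the $C_p$-invariant cycle $\xi^{\otimes p}$ in the $p$-fold Hochschild complex.
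\end{thm}

\subsection{Methods of proof}
\textbf{Why characteristic $p$ enters}. The order $v(e)$ is a maximum over all lifts of $e$ to negative cyclic homology. In a family, the best lift at the generic point may have poles at the special point, so the definition gives no inequality between the two orders. The class $\Phi_p(e)$ involves no choice of lift, and its order of vanishing can only increase under specialization. Formula \eqref{eq:order} transports this inequality to characteristic zero.

\textbf{A Frobenius for every algebra}. We construct $\Phi_p$ from the cyclotomic structure on topological Hochschild homology, relative to a free $E_\infty$-ring that is rationally equivalent to the $2$-periodic base. Because the equivalence is rational, each individual Hochschild class lifts after inverting finitely many primes. The algebra itself never has to be lifted. This matters in Theorem \ref{thm:main} i), where the family is not smooth.

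\textbf{Locating the Frobenius}. Modulo $p$, the connection cannot tell a section from its product with $t^p$. We therefore work modulo a fixed power $p^m$. There we combine a crude bound on the poles of $\Phi_p$ with an integer-valued polynomial in the connection, which removes the unwanted polar terms at a bounded cost in precision.

\subsection{Relation to other directions}
\textbf{Non-commutative Hodge theory mod $p$}. The use of a Frobenius on Hochschild homology goes back to Kaledin \cite{Kal}. Its cyclotomic form, and the passage to spectral coefficients at large primes, appear in \cite{Mat}, \cite{KKM} and \cite{Rez}. The relative construction in Section 3.1 is modelled on \cite[Section 11.1]{BMS}. Compatibility with the Getzler-Gauss-Manin connection was proved for $\Z$-graded families in \cite{PVV} and \cite{Rez}.

Two facts are needed to define the spectrum. One is Chen's regularity theorem. The other is the degeneration conjectured in \cite{KS} and proved by Kaledin in the $\Z$-graded case. Both follow quickly once $\Phi_p$ is available, and we include the arguments in Section 4.1.

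If $\xi\in HH^*(\A)$ is viewed as an endomorphism of the diagonal bimodule, the class of $\xi^{\otimes p}$ is an endomorphism of periodic cyclic homology mod $p$. It is our stand-in for the equivariant cap product of \cite{Che1}; compare the Cartier formula of \cite{Rez}. No proof below depends on a comparison of the two.

\textbf{Singularity theory}. Let $f\in\Lambda[z_1,\dots,z_n]$ vanish at the origin. The endomorphism algebra of the Koszul factorization of $f$ is proper over $\Lambda$. Its fibre at $y$ is smooth when $f_y$ has an isolated singularity at the origin \cite{Dyc}. By \cite{Shk}, Theorem \ref{thm:main} i) then specializes to Arnold's conjecture in its original form. Formula \eqref{eq:order} was suggested by the convergence of $F$-thresholds to jumping numbers \cite{HY}\cite{MTW} and by Mazur's recovery of the Hodge filtration from Frobenius \cite{Maz}. Its proof is a finite precision relative of the transfer theorems for $p$-adic differential equations \cite{Chr}.

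Steenbrink's theorem also covers half-open intervals of length one. We make no claim about such intervals, and we do not construct a rational structure or a weight filtration.

\subsection*{Organization}
Section 2 defines the $t$-connection and the spectrum. Section 3 constructs the Frobenius. In Section 4 we prove \eqref{eq:order}, and in Section 5 we deduce Theorem \ref{thm:main}. Section 6 treats traces, and proves Theorem \ref{thm:pos} and Corollary \ref{cor:c}. The appendix contains an elementary interpolation lemma.

\section{The spectrum of a d$(\Z/2)$g algebra}
\subsection{Hochschild invariants}
Gradings are homological, and tensor products and quotients of complexes are derived. Let $R$ be a commutative ring containing $\frac12$, and put $B=R[x^{\pm1}]$ with $|x|=2$. A d$(\Z/2)$g algebra over $R$ is a dg algebra $\A$ over $B$, which we take to be semi-free. It is \emph{proper} if it is perfect over $B$, and \emph{smooth} if it is perfect over $\A\otimes_B\A^{op}$.

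Let $CC(\A)=HH(\A/B)$ be the Hochschild complex with its circle action. Let $u$ be the generator of $H^2(BS^1)$, so that $|u|=-2$, and put $t=ux$. We write
\[
HH_*(\A),\qquad H(\A),\qquad E(\A)=H(\A)[t^{-1}]
\]
for $\pi_0\oplus\pi_1$ of $CC(\A)$, $CC(\A)^{hS^1}$ and $CC(\A)^{tS^1}$, respectively. Elements and bases are always homogeneous. If $HH_*(\A)$ is free over $R$, the perturbation lemma identifies the negative cyclic complex, compatibly with base change, with a complex
\begin{equation}\label{eq:minimal}
(HH_*(\A)[[t]],\partial),\qquad\partial\equiv0\bmod t.
\end{equation}

If $\A$ is proper, the tensor product over $\A$ induces an $S^1$-equivariant pairing
\[
\langle-,-\rangle:CC(\A)\otimes_BCC(\A^{op})\to B.
\]
If $\A$ is also smooth, $CC(\A)$ is perfect over $B$ and the pairing is a duality.

By To\"en's theorem \cite{To}, in the $\Z/2$-graded form used in \cite[Section 5]{Che2}, a smooth proper algebra over a commutative ring descends to a smooth proper algebra over a finitely generated subring.

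\begin{mydef}
A \emph{good ring} is a domain $R$ with an \'etale map $\Z[1/N][s_1,\dots,s_d]\to R$, where $N$ is even.
\end{mydef}
Every finitely generated domain of characteristic $0$ has a good localization. So every smooth proper algebra over $K$ has a smooth proper model over a good subring, with free Hochschild homology.

\subsection{The $t$-connection}
Give $x$ weight $1$. Shifting the weight $w$ part by $2w$ is symmetric monoidal, and it turns $B$ into an ordinary Laurent polynomial ring. After this shift, $HH(B/R)$ has only $\pi_0$ and $\pi_1$, the latter generated by $dx/x$. Hence $HH(B/R)\to B$ is an $S^1$-equivariant square-zero extension by $B[1]$. Its boundary map
\begin{equation}
\delta:B\to B[2]
\end{equation}
is an equivariant $HH(B/R)$-linear derivation. We choose its sign so that it induces $ux\partial_x$ on $\pi_*B^{hS^1}$. Tensoring with $HH(\A/R)$ over $HH(B/R)$ gives $\delta:CC(\A)\to CC(\A)[2]$.

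The operator $u^{-1}\delta$ is the Getzler-Gauss-Manin connection along $x\partial_x$, cf.\ \cite{Get}\cite{PVV}. Define
\begin{equation}
\theta:=u^{-1}\delta-\tfrac n2\qquad\textrm{on }\pi_nCC(\A)^{tS^1}.
\end{equation}
Then $\theta$ commutes with $x$ and with $R$, it satisfies $\theta t=t(\theta+1)$, and $t\theta$ acts on $H(\A)$. This is the $t$-connection of \cite{KKP} along $t\partial_t$, cf.\ \cite[Section 2.4]{Che2}.

The construction is natural for $B$-linear functors and for base change in $R$. Since $\delta$ is a derivation, $\theta$ satisfies the Leibniz rule for external products, so the pairing is horizontal. Reversing the circle gives an isomorphism $H(\A^{op})\cong H(\A)$ that commutes with $\theta$ and sends $t$ to $-t$.

\subsection{The $V$-filtration}
Let $\A$ be smooth and proper over $K$, and let $r=\dim HH_*(\A)$. The following is proved in Section 4.1. Part ii) is the main theorem of \cite{Che2}.

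\begin{prop}\label{prop:basic}
i) $H(\A)$ is free over $K[[t]]$, and $H(\A)/t=HH_*(\A)$.

ii) $(E(\A),\theta)$ has a regular singularity with rational exponents.
\end{prop}
By ii), $E(\A)$ has a unique decreasing filtration by $\theta$-stable $K[[t]]$-lattices $V^\alpha$, $\alpha\in\Q$, with the following properties: it is left continuous with discrete jumps, $tV^\alpha=V^{\alpha+1}$, and $\theta-\alpha$ is nilpotent on $V^\alpha/V^{>\alpha}$.

\begin{mydef}
For nonzero $e\in HH_*(\A)$, let $v(e)$ be the largest $\alpha$ such that $e$ lifts to $H(\A)\cap V^\alpha$. Put $v(0)=\infty$. The \emph{spectrum} $\Sp(\A)$ contains $\alpha$ with multiplicity $\dim\{v\geq\alpha\}-\dim\{v>\alpha\}$.
\end{mydef}
The spectrum is unchanged by extension of $K$. If $\A$ comes from a $\Z$-graded algebra, $HH_n$ has order $-n/2$.

Choose a basis of $HH_*(\A)$ that splits the filtration by $v$, with orders $\alpha_i$, and lift it to $e_i\in H(\A)\cap V^{\alpha_i}$. Then
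\begin{equation}\label{eq:adapted}
V^\alpha=\bigoplus_it^{\lceil\alpha-\alpha_i\rceil}K[[t]]\,e_i.
\end{equation}
Indeed, the elements $t^ae_i$ with $a+\alpha_i=\alpha$ are independent in $V^\alpha/V^{>\alpha}$: dividing a relation by its lowest power of $t$ would contradict the choice of basis.

We call a basis of $H(\A)$ \emph{adapted} if it satisfies \eqref{eq:adapted}. By the uniqueness of $V$, tensor products of adapted bases are adapted, and the dual basis $e_i^*$ of $H(\A^{op})$ is adapted with orders $-\alpha_i$. Therefore
\begin{equation}\label{eq:sym}
\Sp(\A)=\Sp(\A^{op})=-\Sp(\A),
\end{equation}
in each parity, and spectral numbers add under tensor products.

\section{The Frobenius at almost all primes}
In this section $R$ is a good ring and $\A$ is an arbitrary d$(\Z/2)$g algebra over $R$. We write $\A_\Q=\A\otimes\Q$.

\subsection{Construction}
For a spectrum $Y$ with $S^1$-action, let $Y_m$ be its limit over $\mathbb{C}P^{m-1}\subset BS^1$. This functor is lax symmetric monoidal. As a finite limit, it commutes with filtered colimits. If $Y$ is a chain complex, then $Y_m=Y^{hS^1}/u^m$, and for the residual action of $S^1/C_p$,
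\begin{equation}\label{eq:tate}
(Y^{tC_p})_m\simeq Y^{tS^1}/p^m.
\end{equation}
Indeed, the Euler class of $S^1/C_p$ pulls back to $pu$. The case $m=1$ is \cite[Lemma IV.4.12]{NS}, and the general case follows by induction. The cofibre of $Y^{hS^1}\to Y^{tS^1}$ is $Y_{hS^1}[2]$, so
\begin{equation}\label{eq:conn}
\pi_jY^{hS^1}\to\pi_jY^{tS^1}\ \textrm{ is onto if $Y$ is $c$-connective and $j\leq c+1$.}
\end{equation}

Take the free $E_\infty$-algebra over $\mathbb{S}[1/N]$ on generators $s_1,\dots,s_d$ of degree $0$, and let $\bR$ be its \'etale extension with $\pi_0\bR=R$ \cite[Section 7.5]{Lur}. Let $\bB^+$ be the free $E_\infty$-$\bR$-algebra on $x$, and put $\bB=\bB^+[x^{-1}]$. The maps
\[
\bR\to R,\qquad\bB^+\to B^+:=R[x],\qquad\bB\to B
\]
are rational equivalences. We regard $\A$ as a $\bB$-algebra by restriction.

Fix $p\nmid N$. We use the following facts from \cite[Sections III.2, IV.1 and IV.2]{NS}; see \cite[Section 2]{Mat} for categories.
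\begin{itemize}
\item There is a natural, lax symmetric monoidal, equivariant map $\THH\to\THH^{tC_p}$. Its restriction to the algebra itself is induced by the Tate diagonal.
\item The (relative) $\THH$ of an $E_\infty$-algebra is the free $E_\infty$-algebra with $S^1$-action on it.
\end{itemize}

\textbf{Step I}. The equivariant map $\THH(\bR)\to\THH(\bR)^{tC_p}\to R^{tC_p}$ is determined by its restriction to $\bR$, which induces the $p$-th power map $R\to R/p$ on $\pi_0$. Factoring it equivariantly through $\THH(\bR)\to\bR$ amounts to lifting this restriction along $(R^{tC_p})^{hS^1}\to R^{tC_p}$.

By \eqref{eq:tate}, these two rings have even homotopy groups, the map between them is surjective on homotopy, and on $\pi_0$ it is $R^\wedge_p\to R/p$. By freeness and Hensel's lemma, homotopy classes of lifts correspond to lifts of the elements $s_i^p\in R/p$. We choose $s_i^p$, and denote by $\sigma:R\to R_p^\wedge$ the resulting ring map. Base change now gives an equivariant map $\THH(\A/\bR)\to HH(\A/R)^{tC_p}$.

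\textbf{Step II}. In particular we have an equivariant map of $\bR$-algebras $\THH(\bB^+/\bR)\to(B^+)^{tC_p}$. It sends $x$ to a class in $\pi_2(\Z\cdot x^p)^{tC_p}$, which is $\varepsilon x^pu^{p-1}$ for an integer $\varepsilon$. This integer is prime to $p$, since the same construction applies to $\bB$, where $x$ is a unit. As in Step I, the lift
\[
\sigma(x)=\varepsilon x^pu^{p-1}
\]
determines a factorization through $\bB^+$. Inverting $x$ gives an equivariant map $\sigma:\bB\to B^{tC_p}$ of algebras over $\bT:=\THH(\bB/\bR)$. We obtain
\begin{equation}\label{eq:phi}
\varphi:\THH(\A/\bB)=\THH(\A/\bR)\otimes_{\bT}\bB\longrightarrow HH(\A/R)^{tC_p}\otimes_{HH(B/R)^{tC_p}}B^{tC_p}\longrightarrow CC(\A)^{tC_p}.
\end{equation}
This map is equivariant, $\sigma$-linear, lax symmetric monoidal and natural for $B$-linear functors. There is a compatible map for algebras over $B^+$. The construction also commutes with base change to $R[1/g]$, and to $R/s_1$ when that ring is good, because the chosen lifts agree on generators.

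\textbf{Step III}. Apply $(-)_m$ to \eqref{eq:phi}, use \eqref{eq:tate}, and let $p$ vary. The group
\[
\mathcal{E}_m(\A):=\prod_{p\nmid N}\pi_*\big(CC(\A)^{tS^1}/p^m\big)\Big/\bigoplus_{p\nmid N}\pi_*\big(CC(\A)^{tS^1}/p^m\big)
\]
is a $\Q$-vector space, and $\THH(\A/\bB)\otimes\Q=CC(\A_\Q)$. So we get maps
\begin{equation}
\varphi:\pi_*\big(CC(\A_\Q)_m\big)\to\mathcal{E}_m(\A),
\end{equation}
compatible as $m$ varies.

\begin{mydef}
Put $\Phi(e)=\varphi(e)$ if $|e|=0$, and $\Phi(e)=t^{-(p-1)/2}\varphi(e)$ if $|e|=1$. For $m=1$ and $e\in HH_*(\A_\Q)$, we write $\Phi_p(e)$ for the component at $p$.
\end{mydef}
Thus for $e\in H(\A_\Q)$ and fixed $m$, the class $\Phi(e)$ is defined modulo $p^m$ for almost all $p$. It depends only on $e$ modulo $t^m$. \emph{All statements about $\Phi$ are meant in this sense: the classes and the precision $m$ are fixed first, and then $p$ is taken large.}

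\subsection{Properties}
\begin{prop}\label{prop:F}
Let $e\in\pi_n(CC(\A_\Q)_m)$ with $n\in\{0,1\}$.
\begin{enumerate}[label=F\arabic*)]
\item $\Phi(fe)=\sigma(f)\Phi(e)$ for $f\in R_\Q[[t]]$, where $\sigma(t)=\varepsilon p\,t^p$.
\item If $\A$ is proper and $e'$ is a class of degree $n$ for $\A^{op}$, then $\langle\Phi(e),\Phi(e')\rangle=\varepsilon^n\sigma\langle e,e'\rangle$.
\item There is a constant $C$, independent of $p$, such that $t^{Cp}\Phi(e)$ comes from $CC(\A)^{hS^1}/p^m$.
\item $\Phi(t\theta e)=\varepsilon t^p\,\theta\Phi(e)$. Moreover, $t\theta$ is locally nilpotent on $HH_*(\A_\Q)$.
\end{enumerate}
\end{prop}
In F2), the pairing of odd classes is divided by $x$, so as to lie in degree $0$.

\emph{Proof}. F1) follows from $\sigma$-linearity and $\sigma(u)=pu$. F2) follows from naturality, lax monoidality and $\sigma(x)=\varepsilon xt^{p-1}$.

For F3), note that $\A=(\tau_{\geq0}\A)[x^{-1}]$. So for some $j\geq0$, the class $x^je$ comes from the $B^+$-algebra $\tau_{\geq0}\A$. The Hochschild complex of that algebra is connective. By \eqref{eq:conn}, $u^j\varphi(x^je)$ comes from homotopy fixed points. It is equal to $\varepsilon^jt^{pj}\varphi(e)$, which proves F3).

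For F4), we first show that $\delta\varphi=\varphi\delta$ in all degrees. Put $X=\THH(\A/\bB)$ and $\bD=\bB\otimes_\bT\bB$. Inclusion of the second factor gives
\[
\eta:X\to\THH(\A/\bR)\otimes_\bT\bD=X\otimes_\bB\bD.
\]
An equivariant $\bT$-linear map $\psi$ from $\bB$ to a $\bB$-module extends to a $\bB$-linear map $\bar\psi$ on $\bD$, and $\mathrm{id}\otimes\psi=(\mathrm{id}\otimes\bar\psi)\eta$.

Rationally, $\bT$ is $HH(B/R)\otimes\Q$, whose homotopy is exterior on $dx/x$. The Ext algebra of $B_\Q$ over it is polynomial on $\delta$ in each weight. So the maps $\overline{\delta^a}$ give an equivariant equivalence $\bD_\Q\simeq\bigoplus_{a\geq0}B_\Q[2a]$. If $\omega_a$ denotes the generator of the $a$-th summand, then
\begin{equation}\label{eq:taylor}
\eta(e)=\sum_a\delta^a(e)\,\omega_a.
\end{equation}
This sum is finite, as it lies in a direct sum. For $m=1$ this proves the local nilpotence of $t\theta=x\delta$.

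Now take $\psi=\delta^{tC_p}\circ\sigma:\bB\to B^{tC_p}[2]$. By \eqref{eq:phi} and \eqref{eq:taylor},
\[
\delta\varphi(e)=\sum_ac_a\,\varphi(\delta^ae),\qquad c_a:=\bar\psi(\omega_a)\in\mathcal{E}_m(B).
\]
The $c_a$ do not depend on $\A$ or $e$, and they are compatible as $m$ varies. For $\A=B$ and $e=x^i$ the identity becomes
\[
pu\cdot i=\sum_{a<m}c_a(pu)^a\,i^a\qquad(i\in\Z).
\]
Since $\mathcal{E}_m(B)$ is a $\Q$-vector space, we may compare the coefficients of $i^a$. This determines $c_a$ modulo $p^{m-a}$. As $m$ is arbitrary, $c_1=1$ and $c_a=0$ for $a\neq1$. Hence $\delta\varphi=\varphi\delta$.

Finally, $t\theta e=x\delta e-\frac n2te$. Therefore $\varphi(t\theta e)=\varepsilon t^p(u^{-1}\delta-\frac{pn}2)\varphi(e)$. Multiplying by $t^{-n(p-1)/2}$ gives F4).\qed

\section{The order formula}
In this section $\A$ is smooth and proper over a good ring $R$, and $HH_*(\A)$ is free of rank $r$. We abbreviate $H=H(\A)$ and $E=E(\A)$.

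\subsection{Proof of Proposition \ref{prop:basic}}
Choose dual bases $e_i$ of $HH_*(\A)$ and $e_i^*$ of $HH_*(\A^{op})$. By F2), the matrix $\langle\Phi_p(e_i),\Phi_p(e_j^*)\rangle$ is invertible. So for every maximal ideal $\mathfrak{m}\subset R$ of large residue characteristic, the periodic cyclic homology of $\A\otimes R/\mathfrak{m}$ has dimension at least $r$. The differential $\partial$ in \eqref{eq:minimal} therefore vanishes modulo $\mathfrak{m}$. These ideals have zero intersection, so $\partial=0$. Thus $H$ is free over $R[[t]]$, compatibly with base change. This proves i).

Lift the two bases to dual bases of $H$ and $H(\A^{op})$. By F2) again,
\begin{equation}\label{eq:basis}
\Phi(e_1),\dots,\Phi(e_r)\ \textrm{ is a basis of $E/p^m$ over $(R/p^m)((t))$.}
\end{equation}

Let $(w_{ij})$ be the matrix of $t\theta$ on $HH_*(\A)$. By F4) it is nilpotent, and
\[
\theta\Phi_p(e_i)=\varepsilon^{-1}t^{-p}\sum_jw_{ij}^p\,\Phi_p(e_j).
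\]
The coefficients commute with $\theta$ mod $p$, so $\theta^r\Phi_p(e_i)=0$. Hence the $p$-curvature $\theta^p-\theta$ is nilpotent. Katz's criterion says that a connection on a finite free $R((t))$-module with nilpotent $p$-curvature for almost all $p$ is regular with rational exponents over $\mathrm{Frac}\,R$; see \cite[Theorem 13.0]{Ka}, and \cite[Section 3]{PS} for the formal version. This proves ii).\qed

\subsection{Proof of \eqref{eq:order}}
For $0\neq g\in R$, the map $R/p\to R[1/g]/p$ is injective for almost all $p$. So we may localize $R$. Being adapted is a condition modulo a fixed power of $t$. We may therefore assume that $H$ has a basis $e_i$ which is adapted over $\mathrm{Frac}\,R$, with orders $\alpha_i$.

Put $V^\alpha=\bigoplus_it^{\lceil\alpha-\alpha_i\rceil}R[[t]]e_i\subset E$, and define $V^\alpha_\Q$ in the same way over $R_\Q[[t]]$. The quotient $E/V^\alpha$ has no $p$-torsion. Let $\ell$ be a common denominator of the $\alpha_i$, and put $\Theta=\ell\theta$. Then
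\begin{equation}\label{eq:raise}
(\Theta-j)^r\,V^{j/\ell}\subset V^{(j+1)/\ell}\qquad(j\in\Z).
\end{equation}

\begin{prop}\label{prop:est}
For almost all $p$, we have $\Phi(e_i)\in V^{p\alpha_i}$ modulo $p$.
\end{prop}
\emph{Proof}. \textbf{Step I: generalized eigenvectors}. Fix an integer $\nu\geq\max_{i,j}(\alpha_i-\alpha_j)$, and put $k_j=\ell(\alpha_j+\nu)$. The operator $\Theta-k_j$ is invertible on $V_\Q^{>k_j/\ell}$. Hence there are elements
\[
g_j\in t^\nu e_j+V_\Q^{>k_j/\ell}\qquad\textrm{with}\qquad(\Theta-k_j)^rg_j=0.
\]
The lattice $V_\Q^{k_j/\ell}$ is $\theta$-stable and lies in $H(\A_\Q)$. On it, F1) and F4) give $\theta\Phi=p\,\Phi\theta$. So at any fixed precision, $f_j:=\Phi(g_j)$ satisfies
\begin{equation}\label{eq:eigen}
(\Theta-pk_j)^rf_j=0.
\end{equation}
The $t^{-\nu}g_j$ have the same leading terms as the $e_j$. Thus $t^{2\nu}e_i=\sum_jc_{ij}g_j$ with $c_{ij}\in t^{\lceil\alpha_i-\alpha_j\rceil+\nu}R_\Q[[t]]\subset R_\Q[[t]]$. By F1),
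\begin{equation}\label{eq:expand}
(\varepsilon p\,t^p)^{2\nu}\,\Phi(e_i)=\sum_j\sigma(c_{ij})f_j.
\end{equation}
Put $m=2\nu+1$. It suffices to prove that
\begin{equation}\label{eq:goal}
f_j\in V^{pk_j/\ell}+p^mE.
\end{equation}
For then the right side of \eqref{eq:expand} lies in $V^{p(\alpha_i+2\nu)}+p^mE$, and we can cancel $(\varepsilon pt^p)^{2\nu}$.

\textbf{Step II: choice of constants}. Put $m'=m+2\nu+2r$. By F3) at precision $m'$, there is an integer $C\geq1$ such that
\begin{equation}\label{eq:crude}
f_j\in V^{(pk_j-Cp)/\ell}+p^{m'}E.
\end{equation}
Put $L=r(C+1)$ and $M=L+m'$. None of these constants depends on $p$. From now on we work in $E/p^M$, with $p$ large.

Lemma \ref{lem:poly} provides a polynomial $Q\in\Z_{(p)}[X]$ such that
\begin{enumerate}[label=\alph*)]
\item $Q\equiv p^L$ modulo $(X-pk_j)^r$;
\item $Q$ is divisible by $\prod_{i=1}^{Cp}(X-pk_j+i)^r$;
\item $Q$ lies in the ideal $(p^{L-2r},(X-a)^r)$ for every $a\in\Z$.
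\end{enumerate}

\textbf{Step III: removing the poles}. By \eqref{eq:eigen}, each $t^af_i$ is killed by $(\Theta-\ell a-pk_i)^r$. By c), $Q(\Theta)$ sends it into $p^{L-2r}E$. By \eqref{eq:basis} and \eqref{eq:expand}, $p^{2\nu}E$ lies in the span of the $f_i$ over Laurent series. Since $Q(\Theta)$ is $R$-linear and $t$-adically continuous,
\begin{equation}\label{eq:bounded}
Q(\Theta)\,(p^{2\nu}E)\subset p^{L-2r}E.
\end{equation}
Write $f_j=f'+p^{m'}h$ as in \eqref{eq:crude}. By b) and \eqref{eq:raise}, $Q(\Theta)f'\in V^{pk_j/\ell}$. By a), \eqref{eq:eigen} and \eqref{eq:bounded},
\[
p^Lf_j=Q(\Theta)f_j=Q(\Theta)f'+p^{m+2r}Q(\Theta)(p^{2\nu}h)\;\in\;V^{pk_j/\ell}+p^{L+m}E.
\]
As $M\geq L+m$ and $E/V^{pk_j/\ell}$ has no $p$-torsion, \eqref{eq:goal} follows.\qed

Now let $e=\sum_ia_ie_i\in HH_*(\A_\Q)$ be nonzero. By Proposition \ref{prop:est}, $\Phi_p(e)=\sum_ia_i^p\Phi_p(e_i)$ lies in $V^{pv(e)}$ mod $p$.

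Choose $i$ with $a_i\neq0$ and $\alpha_i=v(e)$. The same proposition for $\A^{op}$ gives $\Phi_p(e_i^*)\in V^{-p\alpha_i}$. If $\Phi_p(e)$ were in $V^{>p\alpha_i}$, then $\langle\Phi_p(e),\Phi_p(e_i^*)\rangle$ would be divisible by $t$. But by F2) this pairing is a unit times the constant $a_i^p$, which is nonzero in the reduced ring $R/p$ for large $p$.

So $\Phi_p(e)$ has order exactly $p\,v(e)$ in the $V$-filtration mod $p$. That order differs from $\ord$ by at most $\max_i|\alpha_i|$, which proves \eqref{eq:order}.\qed

\section{Semicontinuity of the spectrum}
\subsection{Reduction to a divisor}
We work in the setting of Theorem \ref{thm:main} i), with $y_0\neq y_1$. Inside the closure of $y_1$, blow up the closure of $y_0$ and normalize. This produces a discrete valuation ring $O$, essentially of finite type over $\Q$, whose two points map to $y_1$ and $y_0$.

Write $O=R_{(s)}$, where $R$ is a good ring receiving a map from $\Lambda$, the coordinate $s=s_1$ is a uniformizer, and $R_0=R/s$ is good. Let $K_1$ and $K_0$ be the fraction fields of $R$ and $R_0$. Replace $\A$ by its base change to $R$, and put
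\[
\A_1=\A[1/s],\qquad\A_0=\A\otimes_RR_0.
\]

Smoothness of a proper algebra spreads out from the generic point. Indeed, a perfect bimodule together with its equivalence to the diagonal extends to an open set as a map of bimodules. The cone is perfect over $B$ and vanishes generically, so it vanishes on a smaller open set. After inverting an element of $R\setminus(s)$, we may therefore assume that $\A_0$ and $\A_1$ are smooth and proper with free Hochschild homology.

\begin{lemma}\label{lem:formal}
The $s$-adic completions of $CC(\A)$ and of $CC(\A)_k/p$ have homotopy groups without $s$-torsion, for all $k$ and $p$.
\end{lemma}
\emph{Proof}. The $s$-adic completion of $R$ is $R_0[[s]]$. By the perturbation lemma, the $s$-completed negative cyclic complex is homotopy equivalent to a complex $(HH_*(\A_0)[[s,t]],\partial)$. By Section 4.1, $\partial\equiv0\bmod s$. It suffices to show that $\partial=0$.

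Extend scalars to $K_0((t))[[s]]$. The resulting complex computes the periodic cyclic homology of a formal deformation over $K_0[[s]]$. Its homology carries Getzler's connection along $\partial_s$ \cite{Get}. A finitely generated module with such a connection over a power series ring in characteristic zero is torsion-free. A nonzero differential divisible by $s$ would produce torsion. So $\partial=0$.\qed

\subsection{Specialization of Hochschild classes}
For $e\in HH_*(\A)$, let $e_1$ and $e_0$ be its images in $HH_*(\A_1)$ and $HH_*(\A_0)$.

\begin{prop}\label{prop:spec}
We have $v(e_0)\geq v(e_1)$.
\end{prop}
\emph{Proof}. Restriction to $\A_0$ factors through the $s$-adic completion. If $e_1=0$, then $e$ is $s$-power torsion, and $e_0=0$ by Lemma \ref{lem:formal}. So assume that $e_1$ and $e_0$ are nonzero.

Section 3 applies to $\A$, although $\A$ need not be smooth. For large $p$ it gives a class $\Phi_p(e)$ that restricts to $\Phi_p(e_1)$ and $\Phi_p(e_0)$. Write $\Phi_p(e)=t^{-a}f$ with $f\in\pi_*(CC(\A)^{hS^1}/p)$, and put $k=a+\ord\,\Phi_p(e_1)\geq0$. We have
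\[
\pi_*(CC(\A)_k/p)[1/s]=H(\A_1)/(p,t^k)
\]
in degrees $0$ and $1$, and $f$ maps to zero there. So the image of $f$ in $\pi_*(CC(\A)_k/p)$ is killed by a power of $s$. By Lemma \ref{lem:formal} it vanishes in the completion, and hence in $H(\A_0)/(p,t^k)$. Thus
\[
\ord\,\Phi_p(e_0)\geq\ord\,\Phi_p(e_1).
\]
Divide by $p$, let $p\to\infty$, and apply \eqref{eq:order} to $\A_0$ and $\A_1$.\qed

\subsection{Proof of Theorem \ref{thm:main}}
i) Let $M=HH_*(\A)\otimes_RO$, and let $\bar M$ be its image in $HH_*(\A_{K_1})$. Choose classes in $HH_*(\A^{op})$ that form a basis over $K_1$. Because $\A$ is proper over $R$ and smooth over $K_1$, pairing with these classes embeds $\bar M$ into a finite free $O$-module. So $\bar M$ is a lattice. Also, the long exact sequence for multiplication by $s$ shows that $M/sM$ injects into $HH_*(\A_{K_0})$.

Let $W\subset HH_*(\A_{K_1})$ be the subspace where $v\geq\beta$, in a given parity. Lift a basis of the saturated sublattice $W\cap\bar M$ to $M$. The lifts are independent in $\bar M/s\bar M$. They are therefore independent in $M/sM$, and so in $HH_*(\A_{K_0})$. After multiplication by units of $O$ they come from $HH_*(\A)$, so their images have $v\geq\beta$ by Proposition \ref{prop:spec}. This proves \eqref{eq:semi}.

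ii) By To\"en's theorem, we may assume that $\A$ is smooth and proper over a finitely generated ring $\Lambda$. Since $\mathrm{Spec}(\Lambda\otimes\Q)$ is Noetherian, it suffices to compare a point $y_1$ with a specialization $y_0$. Now $CC(\A)$ is perfect, so Lemma \ref{lem:formal} shows that the two spectra have the same size in each parity. By \eqref{eq:sym}, inequality \eqref{eq:semi} also holds with $\alpha<\beta$ in place of $\alpha\geq\beta$. The two inequalities add up to an equality, so both are equalities.\qed

\begin{rmk}
The last argument uses only the equality of sizes. So in Theorem \ref{thm:main} i), the two spectra agree whenever $\dim HH_*(\A_{y_0})=\dim HH_*(\A_{y_1})$. For matrix factorizations this is Varchenko's theorem on $\mu$-constant families.
\end{rmk}

\section{Equivariant powers and positivity}
\subsection{The Frobenius of a trace}
Let $\A$ be smooth and proper over $K$, and let $\xi$ be an endomorphism of degree $n\in\{0,1\}$ of a perfect module $P$. After replacing $\A$ by the Morita equivalent algebra $\mathrm{End}(\A\oplus P)$, we may assume that $\xi\in\pi_n\A$. Its \emph{trace} $\tr(\xi)$ is its image in $HH_*(\A)$. Choose a model as in Section 4 over which $\xi$ is defined.

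The class $\tr(\xi)$ comes from $\A\to\THH(\A)$. So $\varphi(\tr\,\xi)$ is the image of the Tate diagonal of $S^n$ under
\begin{equation}\label{eq:power}
((S^n)^{\wedge p})^{tC_p}\to(\Z\cdot\xi^{\otimes p})^{tC_p}\to CC(\A)^{tC_p}.
\end{equation}
In the middle term, the Tate diagonal is the Euler class of $n$ copies of the reduced regular representation. This is a unit times $u^{n(p-1)/2}$, and the power of $u$ cancels against the normalization of $\Phi$. Hence $\Phi_p(\tr\,\xi)$ is a unit multiple of $[\xi^{\otimes p}]$, where degrees are read modulo $2$ by means of $x$. This completes the proof of Theorem \ref{thm:order}.

\begin{prop}\label{prop:trace}
We have $v(\tr\,\xi)\geq0$. If $\xi^k=0$ in homology, then $v(\tr\,\xi)\geq\frac1{4k}$.
\end{prop}
\emph{Proof}. Let $F$ be the free dg ring $\Z\langle\xi\rangle$ in the first case. In the second case, let $F=\Z\langle\xi,h\rangle$ with $dh=\xi^k$. After localizing $R$, there is a map $F\to\A$. Give $\xi$ weight $1$ and $h$ weight $k$. By \eqref{eq:power}, $\varphi(\tr\,\xi)$ comes from $\pi_n(Y^{tS^1}/p)$, where $Y$ is the weight $p$ summand of $HH(F/\Z)$.

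Define the \emph{excess} of a class to be its degree minus $n$ times its weight. If the homology of $Y$ lies in excess at least $c$, then \eqref{eq:conn} gives
\[
\ord\,\Phi_p(\tr\,\xi)\geq c/2-1.
\]
In the first case we may take $c=0$. By \eqref{eq:order}, it remains to show that in the second case we may take $c=\frac p{2k}-1$.

The subcomplex $\xi^kF\oplus hF\subset F$ is the cone of an isomorphism, so it is acyclic. The quotient is the direct sum of complexes
\[
\bigoplus_{0\leq a<k}\Z\,\xi^a\;\oplus\bigoplus_{1\leq a<k}\xi^ah\,F.
\]
By induction on the weight, homology of $F$ in excess $i$ has weight at most $(2k-1)i+k-1$. So in weight $w$ it has excess at least $\frac w{2k}-1$. Now $Y$ has a finite filtration by length, whose graded pieces are the weight $p$ parts of $F\otimes((F/\Z)[1])^{\otimes j}$. Their homology lies in excess at least $\frac p{2k}-(j+1)+j$, as required.\qed

\emph{Proof of Theorem \ref{thm:pos}}. View $\xi$ as an endomorphism of the diagonal bimodule, which is perfect over the smooth proper algebra $\A\otimes\A^{op}$. The K\"unneth isomorphism and the pairing identify $HH_*(\A\otimes\A^{op})$ with $\mathrm{End}(HH_*(\A))$. Under this identification, $\tr(\xi)$ is the map that $\xi$ induces on $\A\otimes_{\A\otimes\A^{op}}\A$, namely $\xi\cap-$.

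The basis $e_i\otimes e_j^*$ is adapted, with orders $\alpha_i-\alpha_j$. So the coefficient of $e_i$ in $\xi\cap e_j$ vanishes unless $\alpha_i-\alpha_j\geq v(\tr\,\xi)$. Now apply Proposition \ref{prop:trace}.\qed

\subsection{Proof of Corollary \ref{cor:c}}
i) The Calabi-Yau structure identifies $HH_*(\A)$ with the dual of $HH^*(\A)$ as a module. Its socle is therefore one-dimensional. The maximal ideal of $HH^*(\A)$ is nilpotent. By Theorem \ref{thm:pos}, it kills every class of maximal order. So the largest spectral number has multiplicity one, and by \eqref{eq:sym} so does the smallest.

ii) Additivity and non-negativity were shown in Section 2.3. If $\hat c=0$, then i) gives $HH^*(\A)=K$. The diagonal bimodule is then an exceptional object of $\mathrm{Perf}(\A\otimes\A^{op})$. Its left and right orthogonals agree by the Calabi-Yau property, so it generates a direct factor. This category has Hochschild cohomology $K$, so the factor is the whole category.

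It follows that the homology of $\A\otimes\A^{op}$ is the endomorphism algebra of a $\Z/2$-graded vector space. Hence the homology of $\A$ is a simple $\Z/2$-graded algebra. Such an algebra is separable, so $\A$ is formal, and it is Morita equivalent to $K$ or $\mathrm{Cl}_1$.

iii) This follows from Theorem \ref{thm:main}, with $\beta=\hat c(\A_{y_1})/2$ in \eqref{eq:semi}.\qed

\appendix
\section{An interpolation polynomial}
\begin{lemma}\label{lem:poly}
Let $r,C\geq1$ and $k$ be integers, let $p>C$ be prime, and put $L=r(C+1)$. There is $Q\in\Z_{(p)}[X]$ such that
\begin{enumerate}[label=\alph*)]
\item $Q\equiv p^L$ modulo $(X-k)^r$;
\item $Q$ is divisible by $\prod_{i=1}^{Cp}(X-k+i)^r$;
\item $Q\in(p^{L-2r},(X-a)^r)$ for every $a\in\Z$.
\end{enumerate}
\end{lemma}
\emph{Proof}. Let $P(X)=\binom{X-k+Cp}{Cp}$. Then $P(k)=1$, and the roots of $P$ are $k-1,\dots,k-Cp$. Since $(Cp)!$ has $p$-adic valuation $C$, we have $p^CP\in\Z_{(p)}[X]$. For $1\leq i<p^2$,
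\[
\binom{pY}{i}=\frac{pY}{i}\prod_{j=1}^{i-1}\Big(\frac{pY}j-1\Big)\in\Z_{(p)}[Y].
\]
By Vandermonde's identity, $P(a+pY)\in\Z_{(p)}[Y]$ for every integer $a$. So the $j$-th Taylor coefficient of $P^r$ at $a$ has valuation at least $-j$.

Let $W$ be the Taylor polynomial of $P^{-r}$ at $k$ of degree less than $r$. Since $P(k+pY)$ has constant term $1$, we have $W(k+pY)\in\Z_{(p)}[Y]$, and hence $p^rW\in\Z_{(p)}[X]$. Put $Q=p^LP^rW\in\Z_{(p)}[X]$.

Properties a) and b) hold over $\Q$. They hold over $\Z_{(p)}$ because the divisors are monic. The Taylor coefficients of $Q$ at $a$ of order less than $r$ have valuation at least $L-2r$, which is c).\qed

\end{document}
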